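\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\defn}[1]{\textbf{\emph{#1}}}
\renewcommand{\paragraph}[1]{\vspace{.2cm}\noindent\textbf{#1}}

\title{Tight Bounds for History-Independent Linear Probing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
At load factor $1-1/x$, linear probing can avoid the $\Theta(x^2)$ cost of clustering. Every known way of doing so, however, lets the layout record past operations. The known history-independent versions, whose layout reveals only the current set of keys, still pay $\Theta(x^2)$ per update.

We show that the optimal cost is $\Theta(x\log^{1.5}x)$. We construct a strongly history-independent linear-probing table with this expected update time and with $O(x)$ expected query time. A matching lower bound on the length of the scanned region holds for every open-addressed table, even under approximate weak history independence, and it extends to succinct dictionaries with arbitrary encodings. We also determine the whole trade-off between time and history: if a table with $n$ slots may remember its last $H$ operations, then the optimal update time is $\Theta(\min\{x+n/H,\ x\log^{1.5}x\})$.
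\end{abstract}

\section{Introduction}

Linear probing owes its speed to locality: an operation on a key $u$ scans one interval of memory around the hash $h(u)$. Its weakness is that, at high load, this interval can be long. Recent work has shown how to remove the weakness, provided that the table may keep traces of its recent operations. In this paper we determine how much of the improvement depends on those traces.

\paragraph{Background on linear probing.}
Consider a table with $n$ slots at load factor $1-1/x$. Knuth \cite{Knuth} showed that a classical insertion takes expected time $\Theta(x^2)$. Sorting each run by hash, which is known as \defn{ordered linear probing} \cite{AK,CLM}, brings every query down to expected time $O(x)$. An insertion must still shift the rest of its run, so its cost remains quadratic.

\paragraph{Tombstones, and what they remember.}
Bender, Kuszmaul, and Kuszmaul \cite{BKK} discovered that tombstones break this barrier. Their \defn{graveyard hashing} plants evenly spaced tombstones during rebuilds, and later insertions consume them.

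\begin{theorem}[Graveyard hashing \cite{BKK}]\label{thm:grave}
An ordered linear-probing table at load factor at most $1-1/x$ can be rebuilt in time $O(n)$, into a layout determined by its keys and their hashes, so that each of the next $\Omega(n/x)$ operations takes expected time $O(x)$.
\end{theorem}

Braverman and Kuszmaul then gave an exact analysis of the table that uses only the tombstones left by deletions.

\begin{theorem}[Lazy deletion \cite{BK}]
Let $x\le n^{o(1)}$. Ordered linear probing with tombstones, rebuilt every $\Theta(n/\log^{1.5}x)$ insertions, has amortized expected update time $\Theta(x\log^{1.5}x)$ on the worst workload, and expected query time $O(x)$.
\end{theorem}

Later work deamortizes the rebuilds \cite{Zombie}, handles items of variable length \cite{Catalan}, and obtains near-linear bounds without moving keys \cite{Zamir,KKW}. All of these tables have layouts that depend on the order of past operations. In graveyard hashing, for example, a missing tombstone points to a recent insertion.

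\paragraph{History independence.}
A data structure is \defn{history independent} \cite{Mic,NT} if its state reveals nothing beyond its current contents. This is a privacy guarantee, and it is also a useful tool in algorithm design \cite{Zeno,Kus}. Ordered linear probing without tombstones is a standard example, analyzed by Blelloch and Golovin \cite{BG}, and it underlies recent concurrent constructions \cite{Attiya}. Its updates take time $\Theta(x^2)$. To our knowledge, no better bound has been shown for history-independent linear probing.

There is a reason to suspect that none exists. One can place tombstones by a canonical rule, but an insertion that consumes one must then restore the canonical layout at once. A replacement has to come from somewhere, and the nearest free slot is typically $\Theta(x^2)$ positions away.

\paragraph{This paper: tight bounds for history-independent tables.}
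Our first result shows that clustering can nonetheless be avoided.

\begin{theorem}\label{thm:upper}
Let $x\le n^{1/3}$. There is a strongly history-independent ordered linear-probing table with $n$ slots that, at every load factor up to $1-1/x$, performs each query in expected time $O(x)$ and each insertion or deletion in expected time $O(x\log^{1.5}x)$. It keeps no mutable state outside its array, and every operation scans a single interval containing $h(u)$.
\end{theorem}

The bounds need no amortization, and queries use the usual algorithm. If the array is randomly rotated and divided into pages of $\omega(x\log^{1.5}x)$ slots, then an operation touches $1+o(1)$ pages in expectation. The same guarantee for the table of \cite{BG} needs pages of size $\omega(x^2)$.

Our second result shows that no design does better. The \defn{radius} of an update on $u$ is the largest distance from $h(u)$ to a slot whose key changes. It is a lower bound on the time of any linear-probing update.

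\begin{theorem}\label{thm:lower}
Let $x\le n^{1/3}$, and let the universe have at least $n^4$ keys. Suppose that an open-addressed table supports load factor $1-1/x$ and is weakly history independent, even if only up to total variation distance $0.99$. Then some insertion has expected radius $\Omega(x\log^{1.5}x)$.
\end{theorem}

The table may order its keys in any way, may use any amount of auxiliary memory, and may have arbitrarily slow queries. The proof is an explicit attack. If the radii are small, then a simple statistic of the vacant slots distinguishes the most recently inserted keys from a random sample of keys, with probability $1-o(1)$.

\paragraph{How much history is worth keeping?}
Say that a table has \defn{horizon} $H$ if the distribution of its state depends only on the current set and the last $H$ operations. Horizon $0$ is weak history independence. The horizon plays the role of the rebuild window in \cite{BKK,BK}, but it makes sense for every algorithm. We find the optimal cost for every horizon.

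\begin{theorem}\label{thm:horizon}
Let $x$ and the universe be as in Theorem~\ref{thm:lower}. Among linear-probing tables with horizon $H\ge1$ that support load factor $1-1/x$, the optimal worst-case expected update time is
\[
\Theta\big(\min\{x+n/H,\ x\log^{1.5}x\}\big).
\]
It can be achieved together with expected query time $O(x)$.
\end{theorem}

Thus $O(x)$-time updates require remembering $\Omega(n/x)$ operations, as graveyard hashing does. Remembering $n/(x\log^{1.5}x)$ operations is asymptotically no better than remembering none.

\paragraph{Beyond open addressing.}
Finally, the bound does not depend on storing keys in slots. It persists for dictionaries that compress or encode their contents in any way. Here the radius is the largest distance, in words, from the key's home cell to a probed cell. Section~\ref{sec:succinct} gives the precise model.

\begin{theorem}\label{thm:succinct}
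Let $U=2^w\ge m^5$ and $x\le m^{1/4}$. Consider cell-probe dictionaries with $w$-bit words that store up to $m$ keys from $[U]$ in at most $(1+1/x)\log\binom Um$ bits. Every weakly history-independent one has an insertion of expected radius $\Omega(x\log^{1.5}x)$. There is a strongly history-independent one whose updates have expected radius $O(x\log^{1.5}x)$ and whose queries have expected radius $O(x)$.
\end{theorem}

Our lower bounds concern locality. They do not bound the number of probes made by a table that jumps between distant locations, which is a different question (see \cite{Kus,LLYZ}).

\paragraph{Paper outline.}
Section~\ref{sec:prelim} gives definitions and discusses earlier techniques. Section~\ref{sec:lower} proves the lower bounds for open addressing. Section~\ref{sec:upper} constructs the table and completes Theorem~\ref{thm:horizon}. Section~\ref{sec:succinct} extends both sides to arbitrary encodings.

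\section{Preliminaries and Background}\label{sec:prelim}

\paragraph{Conventions.}
Slots are numbered $0,\dots,n-1$, and distances are cyclic. We take $x$ to be an integer that is at least a sufficiently large constant and at most $n^{1/3}$. The notation $o(1)$ refers to $x\to\infty$, uniformly in $n$. Logarithms are base two. Workloads are oblivious, and their load factor never exceeds $1-1/x$. A table has constant-time access to a read-only \defn{random string}, which includes a fully random hash function $h$.

\paragraph{Open addressing and linear probing.}
In an \defn{open-addressed table}, each key of the current set occupies exactly one slot. Every other slot is \defn{vacant}, whatever else it may hold. In a \defn{linear-probing table}, moreover, an operation on $u$ accesses an interval of slots containing $h(u)$ and takes time at least the length of that interval. A rebuild accesses the whole array.

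In ordered linear probing, a vacant slot is either free or holds a tombstone. Keys and tombstones have hashes, sit at or after their hashes, and are sorted by hash within each run. A query scans rightward from $h(u)$ until it meets $u$, a free slot, or an item with a larger hash. We let a tombstone carry $O(\log n)$ bits in its slot. As usual, hashes are compared after unrolling the cycle.

\paragraph{History independence.}
The \defn{state} of a table consists of its random string and all memory that persists between operations. The table is \defn{strongly history independent} if the state is a function of the random string and the current set. It is \defn{weakly history independent} if any two operation sequences that produce the same set give identically distributed states. In the approximate version, the two distributions need only be close in total variation distance. For horizon $H$, we require identical distributions only when the two sequences also share their last $H$ operations.

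\paragraph{Earlier techniques.}
The closest work is that of Bender, Conway, Farach-Colton, Koml\'os, Kuszmaul, and Wein \cite{Zeno}. They show that history-independent list labeling, with $n$ items and slack $\varepsilon$, costs $\Theta(\varepsilon^{-1}\log^{1.5}n)$ moves per update. We borrow two ideas from them. First, densities along a path of length $L$ in a tree can afford to take random steps of size $1/\sqrt L$, if the steps shrink near the boundary. Second, the imbalances along the path cannot typically be much larger than this. A random walk with the same step size governs the slope of the path constructed in \cite{BK}, although we know of no reduction between that problem and ours.

The list-labeling results do not give our theorems. Their algorithm consults exact subtree sizes. In a hash table, maintaining those would send every update to a counter about $x^2$ slots away. We use a hierarchy of randomly rounded counts instead, relying on the cancellation of independent errors, as in distributed counting \cite{HYZ}. Their lower bound concerns sorted arrays that see only ranks. Ours must allow arbitrary orders, algorithms that exploit hash values, and arbitrary encodings.

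\section{The Lower Bound}\label{sec:lower}

Insert $m=\lfloor(1-1/x)n\rfloor$ distinct, uniformly random keys $u_1,\dots,u_m$, in this order, from a universe of size $U\ge n^4$. The last $k=\lfloor n/x^2\rfloor\ge x$ keys form the \defn{batch}. Let $A_0$ and $A_1$ be the states before and after the batch. We will show that, unless its insertions have large radius, the batch leaves a visible shortage of vacant slots around itself.

Given $h$, the hash of a random key is within expected total variation distance $O(\sqrt{n/U})$ of uniform. At the cost of an additive $o(1)$ in any probability, we may therefore treat the $m$ hashes as independent and uniform, with those of the batch independent of $A_0$.

\subsection{Room and Balance}

A \defn{dyadic interval} is a set $[a2^j,(a+1)2^j)\subseteq[0,n)$ with $a$ an integer. An update on $u$ \defn{touches} the slots within its radius of $h(u)$. It is \defn{confined} to $I$ if it touches only slots of $I$. Define the \defn{room} $V_I(A)$ to be the number of vacant slots of $I$ in state $A$.

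We use only the bounds $n/2\le m\le2n$ and the following three properties. They are immediate here, and Section~\ref{sec:succinct} proves them for a different notion of room.
\begin{description}
\item[Superadditivity.] The value $V_I\in[0,\infty]$ is unchanged by updates that do not touch $I$. If $I$ has halves $I',I''$, then $V_I\ge V_{I'}+V_{I''}$.
\item[Scarcity.] With probability $1-o(1)$, every family of disjoint dyadic intervals has total room at most $21n/x$ in $A_0$.
\item[Consumption.] With probability $1-o(1)$, whenever a batch insertion is confined to a dyadic interval of finite room, it reduces that room by at least $1$.
\end{description}

We first show that neighboring intervals must often have nearly equal room.

\begin{lemma}\label{lem:balance}
Let $\rho$ be a nonnegative function on a complete binary tree of height $J$. Suppose that $\rho\le\mu$ at the root, and that the value at each internal node is at least the average of the values at its children. Then a random root-to-leaf path contains, in expectation, at least $J/2$ internal nodes whose children differ by at most $\delta=60\mu/\sqrt J$.
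\end{lemma}
\begin{proof}
Both $\rho$ and $\sqrt\rho$ are supermartingales along the path. By Markov's inequality, the expected number of internal nodes with $\rho>4\mu$ is at most $J/4$.

Now consider a node with $\rho\le4\mu$ whose children differ by more than $\delta$. Both children have value at most $8\mu$. On $(0,8\mu]$ the second derivative of the square root is at most $-\frac14(8\mu)^{-3/2}$. So the next step reduces $\sqrt\rho$ by at least $\delta^2/(32(8\mu)^{3/2})$ in expectation. The total expected reduction is at most $\sqrt\mu$. Hence the expected number of such nodes is at most $32\cdot8^{3/2}\mu^2/\delta^2<J/4$.
\end{proof}

\subsection{A Test for Recent Insertions}

Set
\[
j_0=\lceil1.1\log x\rceil,\quad j_1=\lfloor1.2\log x\rfloor,\quad J=j_1-j_0,\quad \mu=210/x,\quad \delta=60\mu/\sqrt J .
\]
A \defn{top interval} is a dyadic interval of length $2^{j_1}$ inside $[0,n/4)$. Let $W$ be the union of the top intervals, so that $|W|\ge n/5$.

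Consider a state $A$, a position $z\in W$, and a level $j\in[j_0,j_1)$. Let $I$ be the dyadic interval of length $2^j$ containing $z$, and let $\bar I$ be its sibling. Call $j$ \defn{active} if $z$ lies in the middle half of $I$ and both rooms are finite. For active $j$, let $f_j(A,z)$ be $V_I(A)-V_{\bar I}(A)$ truncated to $[-t_j,t_j]$, where $t_j=\delta2^j+1$. For inactive $j$, let $f_j(A,z)=0$. Define
\[
F(A,z)=\sum_j f_j(A,z),\qquad
\Gamma(A,z)=\#\{\text{active }j:\ |V_I(A)-V_{\bar I}(A)|\le\delta2^j\},
\]
and set both to zero for $z\notin W$. Note that $|F|=O(x^{0.2})$. Write $\bar F(A)$ and $\bar\Gamma(A)$ for the averages over all $n$ positions. Our test statistic is the \defn{score}
\[
X(A)=\frac1k\sum_{u\in\text{batch}}F(A,h(u))-\bar F(A).
\]

The first lemma says that the score is small if the batch played no special role.

\begin{lemma}\label{lem:null}
Suppose instead that $u_1,\dots,u_m$ are inserted in a uniformly random order. This may be followed by deletions and reinsertions of one of these keys, chosen independently and uniformly. Then the final state $A$ satisfies $|X(A)|\le1$ with probability $1-o(1)$.
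\end{lemma}
\begin{proof}
Given the operation sequence and $A$, the batch is a uniformly random $k$-subset of the keys. The average of $F$ over the batch therefore differs from its average over all keys by $O(x^{0.2}/\sqrt k)=o(1)$ in expectation.

The function $F(A,\cdot)$ vanishes outside $W$ and is constant on dyadic intervals of length $2^{j_0-2}$. There are $O(n/x^{1.1})$ of these. On this partition, the empirical distribution of the $m$ hashes has expected $\ell_1$-distance $O(x^{-0.55})$ from uniform. So the average of $F$ over all keys differs from $\bar F(A)$ by $O(x^{-0.35})$ in expectation. Now apply Markov's inequality.
\end{proof}

In the original order, by contrast, each insertion of small radius lowers $F$ at its own hash.

\begin{lemma}\label{lem:step}
Assume the consumption event. Suppose that a batch insertion with hash $z$ and radius $R$ takes $A$ to $A'$, and that all rooms within the top interval of $z$ are finite in $A$. Then
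\[
F(A',z)\le F(A,z)-\Gamma(A,z)+40\delta R .
\]
\end{lemma}
\begin{proof}
If $j$ is active and $2^j>4R$, then the insertion is confined to $I$. It reduces $V_I$ by at least $1$ and leaves $V_{\bar I}$ unchanged. So $f_j$ does not increase, and it drops by at least $1$ if $j$ is counted by $\Gamma$.

An active level with $2^j\le4R$ can raise $f_j$ by at most $2t_j$, and can lose its unit of credit from $\Gamma$. Since $2t_j+1\le5\delta2^j$, these levels cost at most $40\delta R$ in total. The remaining levels contribute zero both before and after.
\end{proof}

We now add up these effects. Let $r^*=J/(4000\delta)=\Theta(x\log^{1.5}x)$.

\begin{proposition}\label{prop:attack}
For every table, with probability $1-o(1)$, either the average radius of the batch exceeds $r^*$, or $X(A_1)\le-J/100$.
\end{proposition}
\begin{proof}
Call a batch key \defn{isolated} if no other batch key hashes within distance $d=x^{1.5}$ of it. With probability $1-o(1)$, all of the following hold:
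\begin{enumerate}
\item the scarcity and consumption events;
\item all but $kx^{-0.4}$ batch keys are isolated;
\item the batch averages of $F(A_0,h(u))$ and $\Gamma(A_0,h(u))$ are within $1$ of $\bar F(A_0)$ and $\bar\Gamma(A_0)$, respectively.
\end{enumerate}
The second statement follows from Markov's inequality, as the expected number of non-isolated keys is $O(kx^{-0.5})$. The third follows from Chebyshev's inequality. Assume these events, and assume that the average radius is at most $r^*$.

By scarcity, the top intervals with $V_I(A_0)>\mu|I|$ cover at most $n/10$ slots, so the others cover at least $n/10$. In each of the latter, apply Lemma~\ref{lem:balance} to the densities $V_I(A_0)/|I|$. Given the interval $I$ containing it, a random position lies in the middle half of $I$ with probability $1/2$. Therefore
\begin{equation}\label{eq:gamma}
\bar\Gamma(A_0)\ge\tfrac1{10}\cdot\tfrac12\cdot\tfrac J2=J/40 .
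\end{equation}

Call a batch key \defn{disturbed} if its hash lies in a top interval touched by another batch insertion. An insertion of radius $R$ can disturb an isolated key only within distance $2R$, because $d\ge2\cdot2^{j_1}$. It thus disturbs at most $4R/d$ isolated keys. In all, at most $kx^{-0.4}+4kr^*/d=O(kx^{-0.4})$ keys are disturbed.

For an undisturbed key, the rooms in its top interval agree with $A_0$ just before its insertion and with $A_1$ just after. So Lemma~\ref{lem:step} holds with $A=A_0$ and $A'=A_1$. For a disturbed key, the same inequality holds with an additive error of $O(x^{0.2})$. Averaging over the batch gives
\[
\frac1k\sum_{u\in\text{batch}}F(A_1,h(u))\le\bar F(A_0)-\bar\Gamma(A_0)+40\delta r^*+O(1).
\]
Finally, the top intervals touched by the batch cover $O(k(r^*+2^{j_1}))=O(nx^{-0.8})$ slots. Hence $\bar F(A_1)=\bar F(A_0)\pm o(1)$. By \eqref{eq:gamma}, we get $X(A_1)\le-J/40+J/100+O(1)\le-J/100$.
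\end{proof}

\subsection{From the Test to the Lower Bounds}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The original order and the random order produce the same set. By Lemma~\ref{lem:null} and approximate history independence, $\Pr[X(A_1)\le-J/100]\le0.99+o(1)$. By Proposition~\ref{prop:attack}, the average radius of the batch exceeds $r^*$ with probability at least $0.01-o(1)$. So some insertion, in some fixed workload, has expected radius $\Omega(r^*)$.
\end{proof}

Under exact weak history independence the bound is also an amortized one. A workload can delete and reinsert the offending key repeatedly, and each reinsertion has the same expected radius.

\begin{lemma}\label{lem:horizon}
In an open-addressed table with horizon $H\ge1$, some update has expected radius $\Omega(\min\{x+n/H,\ x\log^{1.5}x\})$.
\end{lemma}
\begin{proof}
Suppose that every update has expected radius at most $\min\{n/H,r^*\}/200$. Choose $v$ uniformly from $u_1,\dots,u_m$. After the $m$ insertions, delete and reinsert $v$ a total of $\lceil H/2\rceil$ times.

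With probability $1/4-o(1)$, we have $h(v)\in[n/2,3n/4)$. By Markov's inequality, the probability that one of the at most $2H$ extra updates has radius at least $n/5$ is at most $1/20$. The probability that the average radius of the batch exceeds $r^*$ is at most $1/200$. So with probability more than $1/10$, we have $X(A_1)\le-J/100$ and the extra updates do not touch $W$. The final score is then at most $-J/100$.

If the $m$ insertions are randomly ordered, this score has probability $o(1)$ by Lemma~\ref{lem:null}. The two workloads have the same final set and the same last $H$ operations, which is a contradiction.

It remains to show a bound of $\Omega(x)$. For $\lfloor(1-1/x)n\rfloor$ independent uniform hashes, with $n/x^2$ large, the cheapest placement into distinct slots has expected total displacement $\Omega(nx)$ \cite[Section 3]{Zamir}. Deleting a random key vacates its slot, and so has expected radius $\Omega(x)$.
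\end{proof}

\section{The Upper Bound}\label{sec:upper}

We divide the hash range into buckets of length $\Theta(x)$ and give each bucket a few tombstones. A tree divides the available slots among the buckets, using counts that are rounded more coarsely at higher levels. Most updates then change only a small subtree, and they can verify this without looking outside it.

Let $B=28x$, and let $L$ be the largest integer such that $T=B2^L\le x^2/(200\ln x)$. Thus $L=(1-o(1))\log x$ and $2^L=\Theta(x/\log x)$. Let $K=\lfloor n/T\rfloor$. Cut $[0,n)$ at the points $\lfloor tn/(K2^L)\rfloor$ into \defn{buckets}, each of length between $B$ and $2B$.

Group the buckets into $K$ \defn{blocks} of $2^L$ consecutive buckets. Block $i$ starts at $y_i$ and has length $T_i\in[T,2T]$. Its buckets are the leaves, at level $0$, of a complete binary tree. For a node $v$, write $v',v''$ for its children and $N(v)$ for the number of keys that hash into it.

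\subsection{Rounded Counts}

Let $\sigma_0$ be the largest power of two that is at most $1/(5\sqrt L)$, and let $\sigma_k=4^{-k}\sigma_0$. For each $k\in\{0,\dots,L\}$, we define a separate \defn{system} of counts $N_k(v)$.

At a leaf, $N_k(v)=N(v)$. At level $j\ge1$, we round $N_k(v')+N_k(v'')$ to a multiple of $\sigma_k2^j$. By induction, this sum is an integer and a multiple of $\sigma_k2^{j-1}$. If rounding is needed, then a fair coin belonging to the pair $(v,k)$ decides between up and down. The coins are independent and are part of the random string. The rounding error
\[
e_k(v)=N_k(v)-N_k(v')-N_k(v'')
\]
has absolute value at most $\sigma_k2^{j-1}$, and has mean zero given all other coins that are not above $v$.

Call a block \defn{accurate} if $|N_k(v)-N(v)|\le2^{j-k}$ for every $k$, every level $j$, and every node $v$ at level $j$. For a fixed path $v_0,\dots,v_L$ from a leaf to the root, let $W_k$ be the event that the sum of $e_k(v_j)/2^j$ over some range of consecutive levels is less than $-2^{1-k}$.

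\begin{lemma}\label{lem:counts}
Fix the keys and their hashes, and let $v$ be a node at level $j$.
\begin{enumerate}
\item[(a)] Adding or removing a given key changes $N_k(v)$ with probability at most $1/(\sigma_k2^j)$.
\item[(b)] We always have $|N_k(v)-N(v)|\le2^j\sqrt L$.
\item[(c)] A block is accurate with probability at least $1-x^{-15}$.
\item[(d)] We have $\Pr[W_k]\le2\exp(-4^k)$.
\end{enumerate}
The events in (a) and (d) depend only on the coins of system $k$ in that block.
\end{lemma}
\begin{proof}
For fixed coins, $N_k(v)$ is nondecreasing in the bucket counts, and its mean over the coins is $N(v)$. Adding a key under $v$ therefore raises it by a nonnegative multiple of $\sigma_k2^j$ whose mean is $1$. Markov's inequality gives (a).

The difference $N_k(v)-N(v)$ is the sum of the errors in the subtree of $v$. There are $2^{j-i}$ errors at level $i$, each bounded by $\sigma_k2^{i-1}$. These bounds sum to $j\sigma_k2^{j-1}$, which gives (b). Their squares sum to at most $\sigma_k^24^j/2$. Revealed from the bottom up, the errors are martingale differences. By Azuma's inequality, the accuracy condition for $(v,k)$ fails with probability at most $2\exp(-4^k/\sigma_0^2)\le2\exp(-25\cdot4^kL)$. A union bound gives (c).

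For (d), the terms $e_k(v_j)/2^j$ are martingale differences bounded by $\sigma_k/2$. The event $W_k$ forces some prefix sum to exceed $2^{-k}$ in absolute value. By the maximal form of Azuma's inequality, this has probability at most $2\exp(-2\cdot4^k/(L\sigma_0^2))$.
\end{proof}

\subsection{Laying Out a Block}

The \defn{tree allocation} gives each node of block $i$ an integer \defn{capacity} $C(v)$ and a \defn{mode}, which names the system that the node uses. The root has mode $0$ and capacity
\[
C(\mathrm{root})=\max\{N_0(\mathrm{root})+11\cdot2^L,\ T_i-x\}.
\]
An internal node $v$ at level $j$ with mode $k$ computes its spare capacity $s(v)=C(v)-N_k(v')-N_k(v'')$ and splits it evenly:
\[
C(v')=N_k(v')+\lfloor s(v)/2\rfloor,\qquad C(v'')=N_k(v'')+\lceil s(v)/2\rceil .
\]
Let $b(v)=(s(v)+1)/2^j$ and $\tau_k=2+6\cdot2^{-k}$. The children get mode $k$ if $b(v)\ge\tau_k$, and mode $k+1$ otherwise. In words, the spare capacity per bucket performs a random walk down the tree, and we switch to finer counts whenever it drifts too low.

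\begin{lemma}\label{lem:walk}
In an accurate block, every bucket $v_0$ has $C(v_0)\ge N(v_0)+1$. If its mode is greater than $k$, then $W_k$ holds on its path.
\end{lemma}
\begin{proof}
Let $v$ have level $j$ and mode $k$, and let $c$ be an internal child with mode $k'$. From the definitions,
\[
b(c)\ge b(v)+\frac{N_k(c)-N_{k'}(c')-N_{k'}(c'')}{2^{j-1}} .
\]
If $k'=k$, then the last term is $e_k(c)/2^{j-1}\ge-2^{-k-1}$. If $k'=k+1$, then by accuracy it is at least $-3\cdot2^{-k-1}$.

We claim that, going down a path, the first internal node of mode $k$ has $b\ge\tau_k+2^{1-k}$, and every internal node of mode $k$ has $b\ge\tau_k-2^{-k-1}$. The root has $b\ge10=\tau_0+2$. A node that keeps its parent's mode $k$ has a parent with $b\ge\tau_k$, so it satisfies the second bound. The first node of mode $k+1$ has
\[
b\ge\tau_k-4\cdot2^{-k-1}=\tau_{k+1}+2^{-k}.
\]
This proves the claim by induction.

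In particular $b>2$ at level $1$, so $s>3$ there. Leaf counts are exact, so each bucket gets a spare slot. If the mode ever passes $k$, then $b$ falls from at least $\tau_k+2^{1-k}$ to below $\tau_k$ while in mode $k$. This implies $W_k$.
\end{proof}

Number the buckets of the block from $0$, and let $n_t$ be the number of keys in bucket $t$. Let $Y(t)$ be the total length of the first $t$ buckets, and let $P(t)$ be their total capacity. Call the block \defn{regular} if, for all $0\le t<2^L$,
\begin{equation}\label{eq:feasible}
P(t+1)-P(t)\ge n_t+1\qquad\text{and}\qquad P(t)+62x\ge Y(t+1).
\end{equation}
A regular block uses the tree allocation. An irregular block uses instead the \defn{greedy allocation}
\[
P(0)=0,\qquad P(t+1)=\max\{P(t)+n_t+1,\ Y(t+1)\},
\]
which satisfies \eqref{eq:feasible} because $2B=56x$. In both cases, the \defn{demand} of the block is $D_i=P(2^L)\ge T_i-x$.

\begin{lemma}\label{lem:offset}
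Suppose that, for some $\lambda\in[0,1]$ and every $y$, the first $y$ hash values of the block receive $\lambda y\pm Z$ keys. Then both allocations satisfy $|P(t)-Y(t)|\le3Z+3x$ for all $t$. If the block is accurate and $Z\le x$, then it is regular.
\end{lemma}
\begin{proof}
For the greedy allocation, unrolling the recursion gives $0\le P(t)-Y(t)\le2Z+2^L$.

For the tree allocation, let $N_{<t}=n_0+\dots+n_{t-1}$ and $G(t)=P(t)-N_{<t}$. Consider a node at level $j$. The value of $G$ at its midpoint differs from the average at its endpoints by half the difference between $C(v')-N(v')$ and $C(v'')-N(v'')$. By Lemma~\ref{lem:counts}(b), this is at most $2^j\sqrt L$. Summing over the levels, $G$ is within $2^{L+1}\sqrt L\le x$ of its linear interpolation.

Write $\phi=t/2^L$, and let $C$ and $N$ be the capacity and key count of the root. Then
\[
P(t)-Y(t)=(N_{<t}-\phi N)+\phi(C-T_i)+(\phi T_i-Y(t))\pm x .
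\]
The third term is at most $2$ in absolute value, and hence the first is at most $2Z+2$. Also $-x\le C-T_i\le Z+(11+\sqrt L)2^L\le Z+x$. This proves the bound.

If $Z\le x$, then $P(t)\ge Y(t)-6x\ge Y(t+1)-62x$. Lemma~\ref{lem:walk} supplies the other half of \eqref{eq:feasible}.
\end{proof}

\subsection{Laying Out the Table}

Call the table \defn{overloaded} if $\sum_iD_i\ge n$. An overloaded table uses plain ordered linear probing, without tombstones and with ties broken by key. Otherwise, the cyclic recursion
\begin{equation}\label{eq:queue}
q_{i+1}=\max\{0,\ q_i+D_i-T_i\}
\end{equation}
has the unique solution $q_i=\max_{0\le r<K}\sum_{t=i-r}^{i-1}(D_t-T_t)$.

Bucket $t$ of block $i$ receives a \defn{segment} of $P(t+1)-P(t)$ slots, starting at position $y_i+62x+q_i+P(t)$. The segment holds the bucket's keys, sorted by hash and then by key, followed by tombstones. The hash of these tombstones is the last hash value of the bucket. Each also records $q_i$, whether the block is regular, and, if it is, the modes on the bucket's path. This takes $O(\log n)$ bits, since the mode rises by at most one per level.

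Between block $i$ and the next there remain $\max\{0,T_i-D_i-q_i\}\le x$ slots. They hold \defn{filler}: specially marked tombstones with the last hash value of the block.

This layout is a function of the set and the random string. By \eqref{eq:feasible}, every segment contains a tombstone, and every item sits at or after its hash. Items are sorted by hash. Each $D_t-T_t$ is at least $-x$ and their total is negative, so any consecutive sum of them is below $Kx$. All displacements are therefore at most $Kx+O(T)=o(n)$, and cyclic comparisons are unambiguous. The usual query algorithm is thus correct.

\paragraph{Bounding the offsets.}
Fix an operation on a key $u$, and condition on $h(u)$, which lies in some block $i$. Let $\lambda n\le(1-1/x)n$ be the number of other keys. For each block, let $Z$ be $1$ plus the largest deviation, over prefixes of the block, between the number of these keys in the prefix and its mean. Then Lemma~\ref{lem:offset} applies whether or not $u$ is present. Define
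\[
M^+=\max_{0\le r<K}\sum_{t=i+1}^{i+r}(D_t-T_t+2^L),\qquad
M^-=\max_{0\le r<K}\sum_{t=i-r}^{i-1}(D_t-T_t+2^L),
\]
and let $\Psi=M^++M^-+3Z_i+3x$. Note that $q_i\le M^-$. Note also that $\Psi$ depends neither on the coins of block $i$ nor on the presence of $u$.

\begin{lemma}\label{lem:tail}
For $a\ge1$, we have $\Pr[Z_i>ax]\le x^{-30a}$ and $\Pr[\Psi>ax]=O(e^{-\Omega(a)})$.
\end{lemma}
\begin{proof}
A prefix count has variance at most $2T\le x^2/(100\ln x)$. By Bernstein's inequality, it deviates from its mean by more than $ax-1$ with probability at most $2x^{-40a}$. A union bound over prefixes proves the first claim. The same proof works for Poisson counts.

For the second claim, first suppose that the hash values receive independent $\operatorname{Pois}(\lambda)$ numbers of keys. Put $\theta=1/(2x)$ and $\eta=2^L$. We show that each block $t\ne i$ satisfies
\begin{equation}\label{eq:mgf}
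\E\, e^{\theta(D_t-T_t)}\le e^{-\theta\eta}.
\end{equation}
With probability at least $1-x^{-14}$, the block is accurate and has $Z_t\le x$. It is then regular, and $D_t\le\max\{N+12\eta,\ T_t-x\}$, where $N$ is its key count. In all cases $D_t-T_t\le3Z_t+3x$. By Cauchy--Schwarz and the first claim, the exceptional event contributes $O(x^{-7})$ to \eqref{eq:mgf}.

The maximum above is increasing in $N$, so to bound it we may take $\lambda=1-1/x$. A Chernoff bound then gives $\Pr[N<T_t-x]\le x^{-12}$. Using $e^\theta-1\le\theta+\theta^2$ and $T_t\ge28x\eta$, we also have
\[
\E\, e^{\theta(N+12\eta-T_t)}\le\exp\big(12\theta\eta-\theta T_t/(2x)\big)\le e^{-2\theta\eta}.
\]
So the left side of \eqref{eq:mgf} is at most $e^{-2\theta\eta}+O(x^{-7})$. Since $\theta\eta=\Theta(1/\log x)$, this proves \eqref{eq:mgf}.

The blocks are independent in the Poisson model. By the maximal inequality for nonnegative supermartingales, the partial sums of $D_t-T_t+\eta$ along a run of blocks exceed $z$ with probability at most $e^{-\theta z}$.

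Now return to the true distribution. On a region covering at most half of the hash range, its density with respect to the Poisson model is $O(1)$. Indeed, the density is the probability that the Poisson count outside the region takes one particular value, divided by the probability that the total is $\lambda n$. Stirling's formula bounds this ratio by a constant.

Split the blocks other than $i$ into three runs, each covering at most half of the range. Then $M^+$ is at most the sum of the three maximal partial sums, so $\Pr[M^+>z]=O(e^{-\theta z/3})$. The same holds for $M^-$, and the lemma follows.
\end{proof}

\subsection{Updates and Their Analysis}

An update on $u$ proceeds as follows. Let $v_0,\dots,v_L$ be the path from its bucket to the root of its block.
\begin{enumerate}
\item Scan rightward from $h(u)$ to read the segment of $v_0$. If a free slot appears, then the table is overloaded, and we recompute the entire layout. If the block is irregular, go to Step 3. Otherwise let $k^*$ be the mode of $v_0$.
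\item For $j=0,1,\dots,L$, read the segments under $v_j$ and compute $N_k(v_j)$ for all $k\le k^*$, for both the old and the new set. At the first $j$ for which none of these counts changes, recompute the tree allocation below $v_j$ from its current capacity and mode. If its buckets satisfy \eqref{eq:feasible}, write their segments and stop. If they do not, or if there is no such $j$, go to Step 3.
\item Read block $i$ and recompute its allocation. Keeping $q_i$ fixed, apply \eqref{eq:queue} to the following blocks until reaching one that has filler in both the old and the new layout. Rewrite the blocks up to that one. If the scan returns to block $i$ first, recompute the entire layout.
\end{enumerate}

\begin{lemma}\label{lem:correct}
The update produces the canonical layout of the new set.
\end{lemma}
\begin{proof}
Suppose that it stops in Step 2 at $v_j$. For $k\le k^*$, the counts $N_k$ of the ancestors of $v_j$ are unchanged, because $N_k(v_j)$ is. Every ancestor has mode at most $k^*$. By induction from the root, all capacities, modes, and offsets other than those strictly below $v_j$ are unchanged. So the block remains regular and keeps its demand.

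Suppose that it stops in Step 3 at a block with filler. The next offset is zero in both layouts, so the new offsets, together with the untouched ones, solve \eqref{eq:queue} around the whole cycle. The presence of filler implies $\sum_tD_t<n$. The table is therefore not overloaded, and this solution is the unique one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Strong history independence follows from Lemma~\ref{lem:correct}. Every step extends a single interval around $h(u)$. It remains to bound the time.

If the table is overloaded, then $0\le\sum_t(D_t-T_t)\le\Psi-(K-1)2^L$. So $\Psi=\Omega(n/x)$, which has probability $O(e^{-\Omega(n/x^2)})=O(1/n)$. An operation never takes more than $O(n)$ time, so this case contributes $O(1)$. Assume from now on that the table is not overloaded before the operation.

By Lemma~\ref{lem:offset}, the segments under $v_j$ lie within distance $O(\Psi+x2^j)$ of $h(u)$. A query ends by the first slot of the next bucket's segment. It therefore takes time $O(\Psi)$, which is $O(x)$ in expectation. Running Steps 1 and 2 up to level $j$ takes time $O(\Psi+x2^j)$, since computing all counts under $v_j$ takes only $O(L2^j)$ additional time.

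Step 3 takes time $O(x\Psi)$. To see this, suppose that none of the blocks $i+1,\dots,i+r$ has filler in both layouts, where $r<K$. Of the two offset sequences, the one that is larger at block $i+1$ remains at least as large, so it has no filler in any of these blocks. It starts at no more than $M^-+3Z_i+3x$ and stays nonnegative. Hence $\Psi-r2^L\ge0$. The step thus visits $O(1+\Psi/2^L)$ blocks, even when it recomputes the entire table, and these span $O(x\Psi)$ slots.

Let $\mathcal E$ be the event that $Z_i\le x$ and that block $i$ is accurate for both sets. We have $\Pr[\neg\mathcal E]\le x^{-14}$. By Cauchy--Schwarz, the event $\neg\mathcal E$ contributes $O(x\sqrt{\E[\Psi^2]\,x^{-14}})=O(1)$ to the expected time.

On $\mathcal E$, the block is regular for both sets. By Lemma~\ref{lem:walk}, the update continues past level $j$ only on the following event $\mathcal H_j$: for some $k$, the count $N_k(v_j)$ changes, and either $k=0$ or $W_{k-1}$ holds for the old set. Systems $k-1$ and $k$ use independent coins. So, for any fixed $h$, Lemma~\ref{lem:counts} gives
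\[
\Pr[\mathcal H_j\mid h]\le\frac1{\sigma_02^j}\Big(1+\sum_{k\ge1}2e^{-4^{k-1}}4^k\Big)=O\big(\sqrt L/2^j\big).
\]
Given $h$, the event $\mathcal H_L$ depends only on the coins of block $i$, and so is independent of $\Psi$. The expected update time is therefore
\[
O\Big(\E\Psi+\sum_{j<L}x2^j\cdot\frac{\sqrt L}{2^j}+x\,\E\Psi\cdot\frac{\sqrt L}{2^L}\Big)=O(x\log^{1.5}x),
\]
where we used $\E\Psi=O(x)$ and $2^L=\Theta(x/\log x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:horizon}]
The lower bound is Lemma~\ref{lem:horizon}, and Theorem~\ref{thm:upper} achieves $O(x\log^{1.5}x)$ with horizon $0$.

For the other bound, use Theorem~\ref{thm:grave} and rebuild every $\min\{H,\Theta(n/x)\}$ operations, with a uniformly random initial phase. Each operation then takes expected time $O(x)$, plus $O(x+n/H)$ for rebuilding. (If $H\ge n/x$, this is $O(x)$ in total. Otherwise we count only updates toward the rebuild schedule, and let a query leave the state unchanged, so that queries cost $O(x)$.) The current phase is uniform whatever the history. The last rebuild took place within the last $H$ updates, and the set at that time is determined by those updates and the current set. Since queries do not affect the state, we measure the horizon in updates, as the lower bound also does. The table thus has horizon $H$.
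\end{proof}

\section{Extending to Arbitrary Encodings}\label{sec:succinct}

We now prove Theorem~\ref{thm:succinct}. A \defn{dictionary} consists of a cyclic array of $n$ cells of $w$ bits and a read-only random string. Nothing else persists between operations, although an operation may toss fresh coins. The random string assigns each key a \defn{home cell} $h(u)$. The function $h$ is either fully random or balanced, meaning that its preimages differ in size by at most one. The radius of an operation is the largest distance from $h(u)$ to a cell that it reads or writes.

Answers must always be correct, and keys may not be lost silently. That is, an insertion either succeeds or reports that the dictionary is full, and it may do the latter only when at least $m$ keys are present. Given the random string, each reachable array therefore represents a unique set.

\subsection{Lower Bound}

We have $\log\binom Um\le nw\le(1+1/x)\log\binom Um$. It follows that $n/2\le m\le2n$, that $U\ge n^4$, and that $x\le n^{1/3}$. So we can run the experiment of Section~\ref{sec:lower}, once we have a notion of room. There are no vacant slots to count, so we measure how many more keys an interval could absorb on its own.

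Fix the random string, and let $\Lambda=\lceil\sqrt U\rceil$. Let $y$ and $y'$ be possible contents of an interval $I$. Say that $u$ \defn{can take} $y$ to $y'$ if the insertion algorithm for $u$, started with $y$ in $I$, has positive probability of probing only cells of $I$, reporting success, and leaving $y'$ there.

Every $y$ is \defn{$0$-rich}. It is \defn{$(r+1)$-rich} if at least $\Lambda$ keys can each take it to some $r$-rich contents. By induction, $(r+1)$-rich contents are also $r$-rich. Let $V_I(A)$ be the supremum of the $r$ for which the contents of $I$ are $r$-rich.

\begin{lemma}\label{lem:room}
This notion of room satisfies superadditivity, scarcity, and consumption.
\end{lemma}
\begin{proof}
The room of $I$ depends only on its contents. An execution that probes one half of $I$ neither reads nor changes the other. By induction on $a+b$, if the halves are $a$-rich and $b$-rich, then $I$ is $(a+b)$-rich. This is superadditivity.

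If $V_I=r$ is finite, then fewer than $\Lambda$ keys can take the contents of $I$ to $r$-rich contents. There are at most $2n$ dyadic intervals, and each batch key is uniform among at least $U-m$ keys. So consumption fails with probability at most $2nk\Lambda/(U-m)=O(1/x^2)$.

For scarcity, let $\kappa=\lceil20n/x\rceil$. Call a set $S$ of $m-k$ keys \defn{bad} if, in some reachable state representing $S$, some disjoint dyadic intervals have total room at least $\kappa$. From such a state we can make $\kappa$ successful insertions, each chosen as in the definition of richness. At most $3n\le\Lambda/2$ keys are present at any time, so each step offers at least $\Lambda/2$ new keys. This gives at least $(\Lambda/2)^\kappa$ sequences of keys, each with a final array that represents $S$ together with those keys.

The final array determines its set. The array and the ranks of the $\kappa$ added keys within that set therefore determine both $S$ and the sequence. If there are $\beta$ bad sets, then
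\[
\beta(\Lambda/2)^\kappa\le2^{nw}(3n)^\kappa .
\]
Now $\Lambda/(6n)\ge U^{1/5}$, and $\log\binom U{m-k}\ge\log\binom Um-kw\ge nw-2nw/x$. Hence
\[
\beta\Big/\binom U{m-k}\le2^{2nw/x-\kappa w/5}\le2^{-2nw/x}=o(1).
\]
The set held before the batch is uniform and independent of the random string, so scarcity follows.
\end{proof}

Lemma~\ref{lem:null}, Proposition~\ref{prop:attack}, and the proof of Theorem~\ref{thm:lower} now apply unchanged. This proves the lower bound in Theorem~\ref{thm:succinct}, again even up to total variation distance $0.99$.

\subsection{Upper Bound}

We simulate the table of Section~\ref{sec:upper} on $n'=\lceil m/(1-1/x)\rceil$ virtual slots, and compress each bucket. Let $\pi$ be a random permutation of $\{0,\dots,U-1\}$, and give $u$ the virtual hash $\lfloor\pi(u)n'/U\rfloor$. The hashes of any $m+1$ keys are within total variation distance $O(m^2/U)$ of independent and uniform. Radii are $O(m)$, so this error is negligible.

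Put $p=m/U$, $b=\log((1-p)/p)=\Theta(w)$, and $c=\log(1/(1-p))$. Consider a bucket with $Q$ possible keys, of which $N$ are present. Since $\binom QNp^N(1-p)^{Q-N}\le1$, its set of keys can be encoded in $Nb+Qc+1$ bits.

Give virtual slot $i$ exactly $\lfloor(i+1)b\rfloor-\lfloor ib\rfloor$ bits. The bucket's segment has at least $N+1$ slots, so it can hold $Nb$ bits of the code. The rest of the code goes in a fixed \defn{record} of $Qc+O(w)$ bits. The record also stores $N$, the location and length of the segment, the information in its tombstones, and an overload flag. The values $Qc$ differ by $O(1)$ between buckets, so all records can have the same length. Unused bits are zero.

Place each record just before the virtual slots whose indices form its bucket's hash range. Buckets are evenly spaced, so the balanced home cell $\lfloor\pi(u)n/U\rfloor$ is within $O(x)$ words of the record for $u$.

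An operation reads that record directly, and then follows Section~\ref{sec:upper}. It needs only the records and segments of the buckets under $v_j$, or of the blocks visited in Step 3. The distance bounds in the proof of Theorem~\ref{thm:upper} cover both. The expected radii are therefore $O(x)$ for queries and $O(x\log^{1.5}x)$ for updates.

When the virtual table is overloaded, we set every flag and use the other bits to store the rank of the current set among all sets of fewer than $n'$ keys. There are at most $2^{n'b+Uc}$ such sets, so the rank fits. An insertion that would bring the size to $n'$ necessarily reads the whole table, and reports that it is full.

The array is a function of the set and the random string. Its size in bits is
\[
n'b+Uc+O(n'w/x)=mb+Uc+O(mw/x)\le\log\binom Um+O(mw/x),
\]
because $mb+Uc$ is $U$ times the binary entropy of $p$, which is at most $\log\binom Um+\log(U+1)$. Finally, $\log\binom Um=\Theta(mw)$. Replacing $x$ by a constant multiple of itself completes the proof of Theorem~\ref{thm:succinct}. \qed

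\end{document}
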